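\documentclass{amsart}

\usepackage[english]{babel}
\usepackage{amsmath,amssymb,hyperref}

\newcommand{\C}{{\mathbb C}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\cn}[1]{({\mathbb C}^{#1},0)}
\newcommand{\Id}{{\rm Id}}
\newcommand{\ord}{\operatorname{ord}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\newtheorem*{main}{Main Theorem}
\newtheorem{teo}{Theorem}[section]
\newtheorem{pro}{Proposition}[section]
\newtheorem{cor}{Corollary}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{rem}{Remark}[section]
\newtheorem{defi}{Definition}[section]

\title[Analytic classification of unipotent diffeomorphisms]
{Analytic classification of generic tangent to the identity diffeomorphisms in dimension two}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We classify up to analytic conjugacy the generic tangent to the identity germs of
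diffeomorphisms of $\cn{2}$, of any order, and the unipotent germs of Poincar\'e type in
any dimension. Each of them is conjugated to the time-one map of a convergent periodic
vector field of explicit shape, whose coefficients are complete and independent invariants.
The germ embeds in a flow exactly when this vector field is autonomous. We need neither an
arithmetic condition nor a convergent flow in the formal class. The proof uses a Banach
algebra of Fourier--Taylor series in which the homological equation has big denominators.
\end{abstract}

\maketitle

\section{Introduction}
Our goal is the following result.
\begin{main}
Let $\varphi$ be a generic tangent to the identity germ of diffeomorphism of $\cn{2}$ or,
more generally, a unipotent germ of Poincar\'e type of $\cn{n}$. Then $\varphi$ is
analytically conjugated to the time-one map of a convergent periodic vector field
\[ X(z) + \sum c_{\alpha,m,l} \, z^{\alpha} e^{2 \pi i m t} \frac{\partial}{\partial z_{l}} , \]
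where $X$ is a polynomial truncation of the infinitesimal generator of $\varphi$ and the
sum runs over an explicit set of monomials. The coefficients $c_{\alpha,m,l}$ are a complete
system of independent analytic invariants.
\end{main}
The precise statement is theorem \ref{teo:main}. The set of monomials depends on a
parameter $\sigma$, the twist, which has to be large in terms of $\varphi$. The coefficients
range freely over a ball of a weighted $\ell^{1}$ space. They classify up to conjugations
that are tangent to the identity to a fixed finite order. In the generic case, allowing all
tangent to the identity conjugations only adds the translations of $t$
(proposition \ref{pro:full}).

The hypothesis concerns only the leading term. Write $\varphi = \Id + P + h.o.t.$, where
$P$ is homogeneous of degree $k+1 \geq 2$. Suppose that $P(v)=v$ for some $v \neq 0$, and let
$\lambda_{1}, \hdots, \lambda_{n-1}$ be the eigenvalues of $DP(v)$ on $\C^{n}/\C v$. If $0$
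is not in the convex hull of $\lambda_{1}, \hdots, \lambda_{n-1}, 1$ then $\varphi$ is of
Poincar\'e type. For $n=2$ this holds for every $P$ outside a proper real algebraic set. In
any dimension it holds for the dicritical germs and for those with an attracting direction
in the sense of Hakim \cite{Hakim}.

A unipotent germ is the exponential of a formal nilpotent vector field $\log \varphi$, its
infinitesimal generator. We call $\varphi$ {\it embeddable} if $\log \varphi$ converges. The
one-dimensional classification of \'Ecalle \cite{E2} and Voronin \cite{V} compares $\varphi$
on petals with an embeddable germ of its formal class. Comparisons with a convergent model
have been carried out in several variables for special classes: the germs of formal type
$(x,y+x^{k})$ \cite{V2}, unfoldings \cite{Rib:mod}, certain reversible germs \cite{KS}, and
one-resonant germs under a Diophantine condition \cite{CS}. For dicritical germs see
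\cite{Bro}. Rib\'on \cite{Rib} showed that this strategy has a limit, since some unipotent
formal classes in dimension two contain analytic germs but no embeddable one.

For a germ with a non-degenerate characteristic direction, \'Ecalle \cite{E3} constructs
analytic invariants by resurgence. This is the closest earlier work. As far as we know,
neither convergent normal forms nor a description of the moduli space were available for
generic tangent to the identity germs in any dimension $n \geq 2$. The Main Theorem gives
both, and so answers for these germs the holomorphic part of the classification questions
(Q3) and (Q4) of \cite{Abate}. We avoid Rib\'on's obstruction by letting the models depend
periodically on time. Embeddability can then be read off: $\varphi$ is embeddable if and
only if its normal form is autonomous, and it is formally conjugated to an embeddable germ
if all the non-zero frequencies have the same sign (section \ref{sec:emb}).

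Let us explain the proof. For suitable weights the leading part of $\log \varphi$ is
$X_{0} = z^{\mu} \sum \lambda_{l} z_{l} \partial / \partial z_{l}$. We embed $\varphi$ in a
periodic vector field and try to simplify the latter. The homological operator
$\partial / \partial t + X_{0}$ acts by
\[ z^{\alpha} e^{i \omega t} \mapsto i \omega \, z^{\alpha} e^{i \omega t} +
(\lambda \cdot \alpha) \, z^{\alpha + \mu} e^{i \omega t} . \]
Dividing always by $i \omega$ is the averaging method; it leads to the formal classification
and diverges. Dividing always by $\lambda \cdot \alpha$ loses all control of the high
frequencies. We divide by $i \omega$ at the beginning of each chain
$\alpha, \alpha + \mu, \alpha + 2\mu, \hdots$, and by $\lambda \cdot \alpha$ beyond a
threshold of size $\sigma |\omega|$. One monomial of the chain remains, at the threshold.

The difficulty is that the two terms have comparable sizes near the threshold. We use a norm
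whose logarithmic weight is convex and has a corner there. Convexity gives a Banach algebra.
The corner makes one term dominate the other by a definite factor on each side. The inverse
operator then gains a full derivative, and the conjugacy equation is solved by a
contraction. For uniqueness we show that a conjugation between two normal forms, which a
priori is only a germ, extends step by step to the domain of that contraction.

Several ingredients have precedents. The twist was introduced by \'Ecalle \cite{E:twist},
and Teyssier used it to obtain normal forms for parabolic germs in one variable and for
planar resonant saddles \cite{T1,T2}. Monomials whose degree grows linearly with the
frequency occur in the saddle-node normal forms of Sch\"afke and Teyssier \cite{ST}.
Convergence by big denominators is a principle of Lombardi and Stolovitch \cite{LS,Sto}.
Embedding analytic maps in periodic flows is classical (see Kuksin and P\"oschel \cite{KP});
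we prove the version that we need.

\section{Basic facts}
\label{sec:basic}
We identify vector fields and maps with $n$-tuples of series, and we write
$\partial_{l} = \partial / \partial z_{l}$. We say that $h$ conjugates $\varphi$ to
$\varphi'$ if $h \circ \varphi = \varphi' \circ h$.

Fix positive integer weights $p=(p_{1}, \hdots, p_{n})$ and let $\bar{p} = \max p_{l}$. The
{\it degree} of the monomial $z^{\alpha} \partial_{l}$ is $p \cdot \alpha - p_{l}$. The
{\it order} $\ord V$ of an $n$-tuple $V$, which may depend on $t$, is the least degree of its
monomials. If $\ord U>0$ then $DU \cdot V$ and $V \circ (\Id+U) - V$ have order at least
$\ord U + \ord V$. For $e \geq 0$ we define
\[ G_{e} = \{ h \ \text{convergent} : \ord (h - \Id) > e \} , \]
and $\hat{G}_{e}$ is its formal analogue. Then $G_{0}$ is a group of unipotent germs and
$G_{e}$ is a normal subgroup. Two elements $h$, $h'$ agree modulo $G_{e}$ if and only if
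$\ord (h-h')>e$. The exponential is a bijection from the formal vector fields of positive
order onto $\hat{G}_{0}$, and $\ord (\exp V - \exp V') = \ord (V-V')$.

\begin{defi}
A germ $\varphi$ is of Poincar\'e type if, for some coordinates and weights, there is a
vector field
\[ X_{0} = z^{\mu} \sum_{l=1}^{n} \lambda_{l} z_{l} \partial_{l}, \qquad
\mu \in \Z_{\geq 0}^{n} \setminus \{0\}, \qquad
0 \notin {\rm conv}(\lambda_{1}, \hdots, \lambda_{n}), \]
such that $\ord (\varphi - \Id - X_{0}) > d$, where $d = p \cdot \mu$.
\end{defi}

\begin{lem}
\label{lem:generic}
Let $\varphi = \Id + P + h.o.t.$, with $P$ homogeneous of degree $k+1 \geq 2$. Suppose that
$P(v)=v \neq 0$ and $0 \notin {\rm conv}(\lambda_{1}, \hdots, \lambda_{n-1},1)$, where the
$\lambda_{l}$ are the eigenvalues of $DP(v)$ on $\C^{n}/\C v$. Then $\varphi$ is of
Poincar\'e type, for weights such that $G_{0}$ contains all tangent to the identity germs.
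If $n=2$ and $P$ is outside a proper real algebraic set, there is such a $v$ with
$\lambda_{1} \notin \R$.
\end{lem}
\begin{proof}
Choose linear coordinates $(x_{1}, \hdots, x_{n-1},y)$ in which $v=(0,\hdots,0,1)$ and the
map induced by $DP(v)$ is upper triangular. Let $p_{l} = 2n + e_{l}$, where $e_{l}=n+l$ for
$l<n$ and $e_{n}=0$. A monomial $x^{\beta} y^{j} \partial_{l}$ has degree
\[ 2n (|\beta| + j - 1) + \sum_{i<n} \beta_{i} e_{i} - e_{l} . \]
Since $e_{l}<2n$, this is positive if $|\beta|+j \geq 2$, and it exceeds $d=2nk$ if
$|\beta|+j \geq k+2$. For $|\beta|+j=k+1$ it exceeds $d$ if $|\beta| \geq 2$, if $l=n$ and
$\beta \neq 0$, or if $x^{\beta}=x_{i}$ with $i>l$. The remaining terms of $P$ form $X_{0}$,
with $z^{\mu}=y^{k}$ and $\lambda_{n}=1$.

Let $n=2$. If $P^{-1}(0)=\{0\}$, a zero of $xP_{2}-yP_{1}$ gives after scaling a vector
$v \neq 0$ with $P(v)=v$. The pairs $(P,v)$ with $P(v)=v \neq 0$ form a connected complex
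manifold of the same dimension as the space of all $P$. The function
$\lambda_{1} = {\rm tr}\, DP(v) - (k+1)$ is not constant on it. Hence
$\{ \lambda_{1} \in \R \}$ projects to a semialgebraic set of positive codimension.
\end{proof}

From now on $p$ and $X_{0}$ are fixed. We also fix an integer $q \geq \max (4d, \bar{p})$,
large in terms of $p$ and $X_{0}$, and a polynomial vector field $X$ with
$\ord (X-X_{0})>d$. We study
\[ {\mathcal D} = \{ \varphi \in G_{0} : \ord (\varphi - \exp X) > q+d \} . \]
Every germ of Poincar\'e type belongs to such a set, with $X$ the part of $\log \varphi$ of
degree at most $q+d$. The letter $C$ denotes constants that depend only on $p$ and $X_{0}$.
The meaning of ``$r$ small'' and ``$\sigma$ large'' may depend on $X$.

A {\it periodic vector field} is an $n$-tuple $Y(t,z)$ of positive order, holomorphic near
$\R \times \{0\}$ and $1$-periodic in $t$. Its flow $\Phi_{t} \in G_{0}$ from time $0$ to
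time $t$ satisfies $\Phi_{t+1} = \Phi_{t} \circ \Phi_{1}$. If $\ord (Y-X)>q+d$ then
$\Phi_{t} \equiv \exp (tX)$ modulo $G_{q+d}$; in particular $\Phi_{1} \in {\mathcal D}$.
A periodic family $H_{t} \in G_{0}$ {\it conjugates} $Y$ to $Y'$ if
\begin{equation}
\label{equ:conj}
\partial_{t} H + DH \cdot Y = Y' \circ H .
\end{equation}
Then $H_{0}$ conjugates the time-one maps. Conversely, if $h$ conjugates the time-one maps
then $H_{t} = \Phi_{t}' \circ h \circ \Phi_{t}^{-1}$ is periodic and satisfies
(\ref{equ:conj}).

We use the polydiscs $\Delta(r) = \{ |z_{l}| < r^{p_{l}} \ \forall l \}$ and the norms
\[ |V|_{r} = \max_{l} \, r^{-p_{l}} \sup_{\Delta(r)} |V_{l}| , \qquad
|V|_{r,T} = \sup_{|\Im t|<T} |V(t,\cdot)|_{r} . \]
A bound on these norms includes the assertion that $V$ is holomorphic on the corresponding
domain. The Schwarz lemma, applied on the curves
$\zeta \mapsto (\zeta^{p_{l}} z_{l})_{l}$, gives
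\begin{equation}
\label{equ:schwarz}
|V|_{\rho} \leq (\rho / r)^{e} |V|_{r} \qquad
\text{if } \rho \leq r \text{ and } \ord V \geq e \geq 0 .
\end{equation}
So if $f \in G_{0}$ and $|f - \Id|_{r} \leq a \leq 1$, then $f$ maps $\Delta(\rho)$ into
$\Delta((1+a) \rho)$ for $\rho \leq r$. Moreover $f$ is $C$-Lipschitz on $\Delta(r/2)$ in the
rescaled coordinates $z_{l}/r^{p_{l}}$. We use these two facts to estimate compositions.

\begin{lem}
\label{lem:flow}
There is $\gamma>0$, depending only on $p$ and $X_{0}$, with the following property. Let $r$
be small and $|t| \leq \gamma r^{-d}$. Suppose that $|R(s,\cdot)|_{2r} \leq \epsilon \leq r^{d}$
for $s$ in the segment $[0,t] \subset \C$. Then the flow of $X+R$ satisfies
\[ |\Phi_{t}^{\pm 1} - \Id|_{r} \leq 1/10 , \qquad
|\Phi_{t}^{\pm 1} - \exp (\pm tX)|_{r} \leq C |t| \epsilon . \]
\end{lem}
\begin{proof}
For small $r$ we have $|X|_{2r} \leq 2 |X_{0}|_{2r} \leq C r^{d}$. Thus, in the rescaled
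coordinates, $X$ and $X+R$ are bounded by $Cr^{d}$ and $Cr^{d}$-Lipschitz on $\Delta(3/2)$.
The first estimate follows for small $\gamma$, and the second is Gronwall's inequality.
\end{proof}

\section{Periodic normal forms}
\label{sec:nf}
We start with the function that defines the threshold. For $\alpha \in \R_{\geq 0}^{n}$ let
$|\alpha| = \sum \alpha_{l}$ and let $\| \alpha \|$ be the euclidean norm. Given $A \geq 0$
we put $\nu(0)=0$ and
\[ \nu(\alpha) = |\lambda \cdot \alpha| \,
\exp \left( A \, \frac{\mu \cdot \alpha}{\| \alpha \|} \right) . \]
The Poincar\'e condition implies that $\nu$ is smooth outside $0$ and comparable to
$|\alpha|$.

\begin{lem}
\label{lem:nu}
We can choose $A$ and $c \in (0,1]$ such that $\nu(\alpha+\mu) \geq \nu(\alpha) + c$ on
$\R_{\geq 0}^{n}$, and such that $A \| \alpha \| + \delta \nu(\alpha)$ is convex on
$\R_{\geq 0}^{n}$ for all small $\delta>0$.
\end{lem}
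\begin{proof}
The derivative of $\log \nu$ in the direction $\mu$ is
\[ \Re \frac{\lambda \cdot \mu}{\lambda \cdot \alpha} +
A \, \frac{\| \mu \|^{2} \| \alpha \|^{2} - (\mu \cdot \alpha)^{2}}{\| \alpha \|^{3}} . \]
Restrict to $\| \alpha \|=1$. The first term is positive near $\mu / \| \mu \|$, and the
coefficient of $A$ is positive outside this point. So the sum is positive for some $A>0$.
The derivative of $\nu$ in the direction $\mu$ is homogeneous of degree $0$, hence it is
bounded below by some $c>0$.

By homogeneity the Hessians of $\| \cdot \|$ and $\nu$ at $\alpha$ have $\alpha$ in their
kernels, and the first one is positive definite on $\alpha^{\perp}$. Convexity follows by
compactness.
\end{proof}

We consider Fourier--Taylor series $V = \sum V_{\mathbf m} {\mathbf m}$ in the monomials
${\mathbf m} = z^{\alpha} e^{i \omega t} \partial_{l}$, where $\omega \in 2 \pi \Z$. As
before, $\deg {\mathbf m} = p \cdot \alpha - p_{l}$.

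\begin{defi}
\label{def:normal}
Let $\sigma>0$. The monomial ${\mathbf m}$ is high if $\nu(\alpha) \geq \sigma |\omega|$,
and low otherwise. It is normal if $\deg {\mathbf m} > q+d$ and either
\begin{itemize}
\item $\omega=0$ and $z^{\mu}$ does not divide $z^{\alpha}$, or
\item $\omega \neq 0$, ${\mathbf m}$ is high, and ${\mathbf m}$ is not $z^{\mu}$ times a
high monomial of degree $>q+d$.
\end{itemize}
A series is $\sigma$-normal if all its monomials are normal.
\end{defi}

\begin{rem}
If $\Re (\lambda_{l} / (\lambda \cdot \mu))>0$ for every $l$, lemma \ref{lem:nu} holds with
$A=0$. For instance, let $X_{0} = y (\lambda x \partial_{x} + y \partial_{y})$ with
$\Re \lambda>0$. For large $\sigma$ the $\sigma$-normal series are
\[ Z_{0}(x) + \sum_{m \neq 0} \sum_{a \geq 0} c_{a,m} \, x^{a} y^{b(a,m)} e^{2 \pi i m t} ,
\qquad c_{a,m} \in \C^{2}, \quad \ord Z_{0} > q+d, \]
where $b(a,m)$ is the least integer $b \geq 0$ with $|\lambda a + b| \geq 2 \pi \sigma |m|$.
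\end{rem}

Next we fix the constants. Let $K$ be such that $\nu(\alpha) \leq K |\alpha|/2$, and let
\[ B = 2 e^{A+K+4}, \qquad M = (64 B^{2})^{d} . \]
We choose $\delta \in (0,1]$ as in lemma \ref{lem:nu} and so small that
\begin{equation}
\label{equ:delta}
6 \delta M (8B)^{d} \leq \gamma , \qquad \delta \, d M K \leq 1 .
\end{equation}
We put $\kappa = \delta c/6$. For $j \in \{0, \hdots, 4\}$ we define the radius
$r_{\sigma,j}$ by
\[ \sigma \, r_{\sigma,j}^{d} = e^{(j-5) \kappa} , \]
and we write $r_{\sigma} = r_{\sigma,0}$. The weight and the norms are
\begin{align*}
W_{\sigma}(\alpha, \omega) &=
\exp \big( A \| \alpha \| + \delta \max (\nu(\alpha), \sigma |\omega|) \big) , \\
\| V \|_{\sigma,j} &=
\sum |V_{\mathbf m}| \, r_{\sigma,j}^{\deg {\mathbf m}} \, W_{\sigma}(\alpha, \omega) , \\
\| V \|_{\sigma,j}' &= \sum (|\alpha| + \sigma |\omega|) \,
|V_{\mathbf m}| \, r_{\sigma,j}^{\deg {\mathbf m}} \, W_{\sigma}(\alpha, \omega) .
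\end{align*}
On series of positive order these norms increase with $j$. We define
\[ {\mathcal B}_{\sigma} = \{ Z \ \sigma\text{-normal} : \| Z \|_{\sigma,2} < \sigma^{-4} \} . \]
Since $q \geq \bar{p}$, a normal monomial satisfies
$|\alpha| \leq p \cdot \alpha \leq 2 \deg {\mathbf m}$, and so
\begin{equation}
\label{equ:cone}
\sigma |\omega| \leq \nu(\alpha) \leq K \deg {\mathbf m} .
\end{equation}
Hence every $Z \in {\mathcal B}_{\sigma}$ is holomorphic near $\C \times \{0\}$. We denote by
$\varphi_{Z} \in {\mathcal D}$ the time-one map of $X+Z$. We can now state the Main Theorem
precisely.

\begin{teo}
\label{teo:main}
There is $q_{0}=q_{0}(p,X_{0})$ such that the following holds for $q \geq q_{0}$.
\begin{enumerate}
\item Let $\varphi \in {\mathcal D}$. For every $\sigma$ that is large in terms of $\varphi$
there is $Z_{\sigma}(\varphi) \in {\mathcal B}_{\sigma}$ such that
$\varphi_{Z_{\sigma}(\varphi)}$ is conjugated to $\varphi$ by an element of $G_{q}$.
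\item There is $\sigma_{0}$, depending only on ${\mathcal D}$, such that if
$\sigma \geq \sigma_{0}$, $Z,Z' \in {\mathcal B}_{\sigma}$ and $h \in G_{q}$ conjugates
$\varphi_{Z}$ to $\varphi_{Z'}$, then $Z=Z'$ and $h=\Id$.
\end{enumerate}
\end{teo}

We end the section with the properties of the norms.
\begin{lem}
\label{lem:sup}
If $\ord V>0$ and $\delta \sigma \geq 1$, then for $0 \leq j \leq 4$ we have
\[ \sup_{t \in \R} |V(t, \cdot)|_{r_{\sigma}} \leq \| V \|_{\sigma,j} \leq
\| V \|_{\sigma,j}' \leq C \, |V|_{B r_{\sigma}, 2 \delta \sigma} . \]
\end{lem}
\begin{proof}
The first two inequalities hold because $W_{\sigma} \geq 1$ and $|\alpha| \geq 1$. We have
$r_{\sigma,j} \leq e^{4} r_{\sigma}$ and $|\alpha| \leq \deg {\mathbf m} + \bar{p}$, so the
choice of $B$ gives
\[ r_{\sigma,j}^{\deg {\mathbf m}} \, W_{\sigma}(\alpha,\omega) \leq
C (B r_{\sigma})^{\deg {\mathbf m}} \, 2^{-|\alpha|} e^{\delta \sigma |\omega|} . \]
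Cauchy's estimates give
$|V_{\mathbf m}| (B r_{\sigma})^{\deg {\mathbf m}} \leq
|V|_{B r_{\sigma}, 2 \delta \sigma} \, e^{-2 \delta \sigma |\omega|}$. Finally the sum of
$(|\alpha| + \sigma |\omega|) 2^{-|\alpha|} e^{- \delta \sigma |\omega|}$ is bounded
independently of $\sigma$.
\end{proof}

\begin{lem}
\label{lem:alg}
There is $\epsilon_{1}>0$, depending only on $p$ and $X_{0}$, such that for $j \leq 3$ and
series of positive order we have
\begin{align*}
\| DU \cdot V \|_{\sigma,j} & \leq C \| U \|_{\sigma,j}' \| V \|_{\sigma,j} , \\
\| V \circ (\Id+U) - V \circ (\Id + \tilde{U}) \|_{\sigma,j} & \leq
C \| V \|_{\sigma,j+1} \| U - \tilde{U} \|_{\sigma,j} .
\end{align*}
In the second inequality we assume
$\| U \|_{\sigma,j}, \| \tilde{U} \|_{\sigma,j} \leq \epsilon_{1}$.
\end{lem}
\begin{proof}
We drop $\sigma$ from the notation. The function $\log W$ is the maximum of
$A \| \alpha \| + \delta \nu(\alpha)$ and $A \| \alpha \| + \delta \sigma |\omega|$. It is
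convex and homogeneous of degree one, hence subadditive. Thus the scalar series form a Banach
algebra for the norm
$\| f \|_{j} = \sum |f_{\alpha,\omega}| r_{j}^{p \cdot \alpha} W(\alpha,\omega)$. We have
$\| V \|_{j} = \sum_{l} r_{j}^{-p_{l}} \| V_{l} \|_{j}$.

Since $\log W$ is $C$-Lipschitz in $\alpha$, we have
$W(\alpha - \beta, \omega) \leq C^{|\beta|} W(\alpha,\omega)$ for $0 \leq \beta \leq \alpha$.
The case $|\beta|=1$ gives the first inequality. Let $1+x = r_{j+1}/r_{j} = e^{\kappa/d}$.
From $\binom{\alpha}{\beta} x^{|\beta|} \leq (1+x)^{p \cdot \alpha}$ we obtain
\[ \| \partial^{\beta} f / \beta! \|_{j} \leq
(C/x)^{|\beta|} \, r_{j}^{- p \cdot \beta} \| f \|_{j+1} . \]
Moreover $\| U^{\beta} - \tilde{U}^{\beta} \|_{j} \leq
r_{j}^{p \cdot \beta} |\beta| \epsilon_{1}^{|\beta|-1} \| U - \tilde{U} \|_{j}$. For small
$\epsilon_{1}$ the second inequality follows by summing Taylor's series.
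\end{proof}

\section{Periodic embeddings}
Lemma \ref{lem:sup} requires periodic vector fields that are holomorphic on strips of width
comparable to $r^{-d}$. Here we construct them.

\begin{pro}
\label{pro:embed}
Let $r$ be small, $T \geq 2$ and $3T \leq \gamma (8r)^{-d}$. Let $\varphi \in {\mathcal D}$
and $\epsilon = |\varphi - \exp X|_{8r}$. Suppose that $T \epsilon$ is smaller than a
suitable constant depending only on $p$ and $X_{0}$. Then $\varphi$ is the time-one map of a
periodic vector field $X+R$ with $\ord R > q+d$ and $|R|_{r,T} \leq C T \epsilon$.
\end{pro}
\begin{proof}
Consider the rectangles
\[ Q_{0} = \{ |\Re t| < 1/4, \ |\Im t|<2T \} , \qquad
Q = \{ -5/4 < \Re t < 1/4, \ |\Im t|<2T \} . \]
We first define a linear operator $S$, from bounded holomorphic functions on $Q_{0}$ to
bounded holomorphic functions on $Q$, such that $f=Sg$ satisfies
\[ f(t-1) - f(t) = g(t) \ \text{ on } Q_{0}, \qquad f(0)=0, \qquad
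\sup |f| \leq CT \sup |g| . \]
Let $\chi$ be a smooth function of $\Re t$, equal to $0$ for $\Re t \leq -1/8$ and to $1$
for $\Re t \geq 1/8$. Put $f_{0} = - \chi g$ on $Q_{0}$, $f_{0}(t) = ((1-\chi) g)(t+1)$ on
$Q_{0}-1$, and $f_{0}=0$ on the rest of $Q$. Then $f_{0}$ is smooth and solves the difference
equation, so $\bar{\partial} f_{0}(t-1) = \bar{\partial} f_{0}(t)$ on $Q_{0}$. The function
\[ v(t) = \iint_{Q_{0}} \cot (\pi (t-s)) \, \bar{\partial} f_{0}(s) \, d{\rm Area}(s) \]
is $1$-periodic and bounded by $CT \sup |g|$, and $\bar{\partial} v = \bar{\partial} f_{0}$
on $Q$. We take $Sg = f_{0} - v - (f_{0}-v)(0)$.

For $t \in Q_{0}$ let $g_{t} = \exp ((t-1)X) \circ \varphi \circ \exp (-tX) - \Id$. It has
order $>q+d$, and lemma \ref{lem:flow} on $\Delta(8r)$ gives $|g_{t}|_{3r} \leq C \epsilon$.
Consider the maps $\eta_{t}(z)$, holomorphic on $Q \times \Delta(2r)$, such that
$\ord \eta > q+d$ and $\sup_{t} |\eta_{t}|_{2r} \leq 1/10$. On this set the operator
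$\eta \mapsto S [ g_{t} \circ (\Id + \eta_{t}) ]$ is bounded by $CT\epsilon$ and is
$CT\epsilon$-Lipschitz. So it has a fixed point, which satisfies $\eta_{0}=0$ and
$|\eta_{t}|_{2r} \leq CT\epsilon$.

Let $\Psi_{t} = \exp (-tX) \circ (\Id + \eta_{t})$. The fixed point equation gives
$\Psi_{t-1} = \varphi \circ \Psi_{t}$ for $t \in Q_{0}$. Therefore
\[ Y = - (D \Psi)^{-1} \partial_{t} \Psi =
(I + D \eta)^{-1} \big( X \circ (\Id + \eta) - \partial_{t} \eta \big) \]
satisfies $Y(t-1,\cdot)=Y(t,\cdot)$ on $Q_{0}$, and it extends to a periodic vector field.
The map $\Psi$ is constant along the solutions of $Y$. Since $\Psi_{-1}=\varphi$ and
$\Psi_{0}=\Id$, the time-one map of $Y$ is $\varphi$. The difference $R=Y-X$ has order
$>q+d$, and Cauchy's estimates for $-1 \leq \Re t \leq 0$ give the bound.
\end{proof}

\section{The homological equation}
A monomial is {\it admissible} if either $\omega=0$ and its degree is $>q$, or
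$\omega \neq 0$ and its degree is $>q+d$. A series is admissible if its monomials are. This
notion does not depend on $\sigma$. We consider pairs $(U,Z)$, with $U$ admissible and $Z$
$\sigma$-normal, and we give them the norm
\[ \| (U,Z) \|_{\sigma,j} = \| U \|_{\sigma,j}' + \sigma \| Z \|_{\sigma,j} . \]
Let $LU = \partial_{t} U + DU \cdot X_{0}$. The next estimate is the heart of the proof.

\begin{pro}
\label{pro:hom}
Let $q$ be large in terms of $p$ and $X_{0}$, and let $j \leq 3$. If $\ord F > q+d$ and
$\| F \|_{\sigma,j} < \infty$, there is a unique pair $(U,Z)$ of finite norm such that
\[ LU + Z = F . \]
It satisfies $\| (U,Z) \|_{\sigma,j} \leq C \sigma \| F \|_{\sigma,j}$.
\end{pro}
\begin{proof}
We drop the indices $\sigma$ and $j$. Note that
$e^{-5 \kappa} \leq \sigma r^{d} \leq e^{-2 \kappa}$. For an admissible monomial we have
$L {\mathbf m} = i \omega \, {\mathbf m} + (\lambda \cdot \alpha) z^{\mu} {\mathbf m}$.
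Relative to $\| {\mathbf m} \|$, the first term has norm $|\omega|$ and the second has norm
\[ b = r^{d} \, |\lambda \cdot \alpha| \, \frac{W(\alpha+\mu,\omega)}{W(\alpha,\omega)}
= r^{d} \, \nu(\alpha) \, e^{\delta J + \theta} , \]
where
\begin{align*}
J &= \max (\nu(\alpha+\mu), \sigma |\omega|) - \max (\nu(\alpha), \sigma |\omega|) , \\
\theta &= A \left( \| \alpha + \mu \| - \| \alpha \| - \mu \cdot \alpha / \| \alpha \| \right) .
\end{align*}
We have $0 \leq J \leq C$ and $0 \leq \theta \leq C/|\alpha|$. Since $|\alpha| > q/\bar{p}$,
we get $\theta \leq \kappa$ for large $q$. In particular $b$ is comparable to
$|\alpha|/\sigma$. There are three cases.
\begin{itemize}
\item ${\mathbf m}$ is high. Then $J \geq c$, so
$b \geq r^{d} \sigma |\omega| e^{6 \kappa} \geq e^{\kappa} |\omega|$.
\item ${\mathbf m}$ and $z^{\mu} {\mathbf m}$ are low. Then $J=0$, so
$b \leq r^{d} \sigma |\omega| e^{\kappa} \leq e^{- \kappa} |\omega|$.
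\item ${\mathbf m}$ is low and $z^{\mu} {\mathbf m}$ is high. Then $z^{\mu} {\mathbf m}$ is
normal.
\end{itemize}

Define $L_{0} {\mathbf m} = i \omega \, {\mathbf m}$ if ${\mathbf m}$ is low and
$L_{0} {\mathbf m} = (\lambda \cdot \alpha) z^{\mu} {\mathbf m}$ if ${\mathbf m}$ is high.
Multiplication by $z^{\mu}$ preserves high monomials. So, by definition \ref{def:normal},
$L_{0}$ is up to non-zero factors a bijection from the admissible monomials onto the
non-normal monomials of degree $>q+d$. In both cases $\sigma \| L_{0} {\mathbf m} \|$ is
comparable to $\max (\nu(\alpha), \sigma |\omega|) \| {\mathbf m} \|$. Hence
\[ C^{-1} \| U \|' \leq \sigma \| L_{0} U \| \leq C \| U \|' . \]
Let $\Pi$ be the projection that deletes the normal monomials. The three cases give
\[ \| \Pi L U - L_{0} U \| \leq e^{- \kappa} \| L_{0} U \| . \]
By the Neumann series, $\Pi L U = \Pi F$ has a unique solution with $\| U \|' < \infty$, and
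$\| U \|' \leq C \sigma \| F \|$. Then $Z = F - LU$ is normal, and
$\sigma \| LU \| \leq C \| U \|'$ gives the bound on $Z$.
\end{proof}

\section{The conjugacy equation}
The next proposition is used with $R=0$ to construct normal forms, and with arbitrary $R$
to extend conjugations.

\begin{pro}
\label{pro:fix}
There are $\epsilon_{0}>0$ and $q_{0}$, depending only on $p$ and $X_{0}$, with the following
property. Let $q \geq q_{0}$, $j \leq 3$ and $\sigma$ large. Let $R$, $R'$ have order $>q+d$
and satisfy $\| R \|_{\sigma,j+1}, \| R' \|_{\sigma,j+1} \leq \sigma^{-2}$. Then there is a
unique pair with $\| (U,Z) \|_{\sigma,j} \leq \epsilon_{0}$ such that $\Id+U$ conjugates
$X+R+Z$ to $X+R'$. Moreover
\[ \| (U,Z) \|_{\sigma,j} \leq C \sigma \| R' - R \|_{\sigma,j} . \]
\end{pro}
\begin{proof}
Equation (\ref{equ:conj}) reads $LU + Z = F(U,Z)$, where
\[ F(U,Z) = (X+R') \circ (\Id+U) - X - R - DU \cdot (X - X_{0} + R + Z) . \]
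This series has order $>q+d$, and $F(0,0)=R'-R$. For large $\sigma$ we have
\[ \sigma \| X+R' \|_{\sigma,j+1} \leq C , \qquad
\sigma \| X - X_{0} + R \|_{\sigma,j} \leq \epsilon_{0} , \]
because $\| X-X_{0} \|_{\sigma,4} = O(\sigma^{-1-1/d})$. Admissible series satisfy
$\| U \|_{\sigma,j} \leq (\bar{p}/q) \| U \|_{\sigma,j}'$. Thus, on the ball of radius
$\epsilon_{0} \leq \epsilon_{1}$, lemma \ref{lem:alg} gives
\[ \sigma \| F(U,Z) - F(\tilde{U},\tilde{Z}) \|_{\sigma,j} \leq
C \left( \frac{1}{q} + \epsilon_{0} \right) \| (U - \tilde{U}, Z - \tilde{Z}) \|_{\sigma,j} . \]
Compose $F$ with the solution operator of proposition \ref{pro:hom}. For small
$\epsilon_{0}$ and large $q$ the resulting map is $1/2$-Lipschitz on the ball. Its value at
$0$ has norm at most $C \sigma \| R'-R \|_{\sigma,j} \leq 2C/\sigma \leq \epsilon_{0}/2$.
The contraction principle ends the proof.
\end{proof}

By lemma \ref{lem:sup}, the operations on series used above agree with the pointwise ones
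near $\R \times \{0\}$. So proposition \ref{pro:fix} is a statement about conjugations of
germs. We now show that such a conjugation extends to a larger domain.

\begin{lem}
\label{lem:ext}
Let $q \geq q_{0}$ and $\sigma$ large. Suppose that $R$ has order $>q+d$ and
\begin{equation}
\label{equ:small}
\sup_{\sigma \leq s \leq M \sigma} \| R \|_{s,2} \leq \sigma^{-5/2} , \qquad
|R|_{8B r_{M \sigma}, 2 \delta M \sigma} \leq \sigma^{-5/2} ,
\end{equation}
and that the same holds for $R'$. Let $h \in G_{q}$ conjugate the time-one map of $X+R$ to
that of $X+R'$, and suppose $|h - \Id|_{4B r_{M \sigma}} \leq 1/\sigma$. Then
$U = \Phi_{t}' \circ h \circ \Phi_{t}^{-1} - \Id$ is admissible and
\[ |h - \Id|_{r_{\sigma}} \leq \| U \|_{\sigma,0}' \leq 1/\sigma . \]
\end{lem}
\begin{proof}
We have $\ord U>q$, since $\Phi_{t}$ and $\Phi_{t}'$ agree modulo $G_{q}$. Equation
(\ref{equ:conj}) then gives $\ord \partial_{t} U > q+d$. Hence $U$ is admissible.

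Let $\rho = B r_{M \sigma}$, $0 \leq \Re t \leq 1$ and $|\Im t| < 2 \delta M \sigma$. By
(\ref{equ:delta}) we have $|t| \leq 3 \delta M \sigma \leq \gamma (4 \rho)^{-d}$. We apply
lemma \ref{lem:flow} on $\Delta(4 \rho)$ and compare $\Id+U$ with
$\exp(tX) \circ \exp(-tX)$. We obtain
\[ |U|_{\rho, 2 \delta M \sigma} \leq C (\sigma^{-1} + \sigma \cdot \sigma^{-5/2}) . \]
Lemma \ref{lem:sup} gives $\| U \|_{M \sigma,0}' \leq C/\sigma \leq \epsilon_{0}$.

Suppose that $\| U \|_{s,0}' \leq \epsilon_{0}$ for some $s \in [\sigma, M \sigma]$. Since
$\sigma^{-5/2} \leq s^{-2}$, proposition \ref{pro:fix} applies with twist $s$ for $j=0$ and
for $j=1$. The solution for $j=0$ is $(U,0)$. The solution for $j=1$ belongs to the ball for
$j=0$, so it is also $(U,0)$. Therefore
\[ \| U \|_{s,1}' \leq C s \, \sigma^{-5/2} \leq 1/\sigma . \]
Let $s' = \max (\sigma, e^{- \kappa} s)$. We have $r_{s',0} \leq r_{s,1}$ and
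$W_{s'} \leq W_{s}$, hence $\| U \|_{s',0}' \leq 1/\sigma \leq \epsilon_{0}$. Starting from
$s=M\sigma$ we reach $s'=\sigma$ in finitely many steps. Finally $h - \Id = U(0,\cdot)$, and
lemma \ref{lem:sup} gives the first inequality.
\end{proof}

\section{End of the proof of the Main Theorem}
\begin{proof}[Proof of theorem \ref{teo:main} (1)]
Since $\ord (\varphi - \exp X) > 5d$, we have
$|\varphi - \exp X|_{8B r_{\sigma}} = o(\sigma^{-5})$ when $\sigma \to \infty$. By
(\ref{equ:delta}) we can apply proposition \ref{pro:embed} with $r = B r_{\sigma}$ and
$T = 2 \delta \sigma$. Together with lemma \ref{lem:sup}, it shows that $\varphi$ is the
time-one map of some $X+R'$ with $\| R' \|_{\sigma,4} = o(\sigma^{-4})$. Proposition
\ref{pro:fix}, with $R=0$ and $j=3$, provides a pair $(U,Z)$ such that
\begin{equation}
\label{equ:level3}
\| Z \|_{\sigma,3} = o(\sigma^{-4}) .
\end{equation}
Thus $Z \in {\mathcal B}_{\sigma}$ for large $\sigma$, and $\Id + U(0,\cdot) \in G_{q}$
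conjugates $\varphi_{Z}$ to $\varphi$.
\end{proof}

\begin{proof}[Proof of theorem \ref{teo:main} (2)]
Let $s_{1} = (16B)^{d} \sigma$. We first prove
\begin{equation}
\label{equ:claim}
|h - \Id|_{r_{s}} \leq 1/s \qquad \text{for all } s \geq s_{1} .
\end{equation}
This holds for all sufficiently large $s$, because $h$ converges and $\ord (h-\Id)>4d$. So it
suffices to deduce it for $s \geq s_{1}$ from its validity for $2s$.

Lemmas \ref{lem:sup} and \ref{lem:flow} give
$|\varphi_{Z} - \exp X|_{r_{\sigma}/2} \leq C \sigma^{-4}$. We have
$8B r_{s_{1}} = r_{\sigma}/2$, so (\ref{equ:schwarz}) implies
\[ |\varphi_{Z} - \exp X|_{8B r_{s}} \leq C \sigma^{-4} (s_{1}/s)^{4} \leq C s^{-4} . \]
By (\ref{equ:delta}) we can apply proposition \ref{pro:embed} with $r=Br_{s}$ and
$T = 2 \delta M s$. It embeds $\varphi_{Z}$ in a vector field $X+R$ with
$|R|_{B r_{s}, 2 \delta M s} \leq C s^{-3}$. By lemma \ref{lem:sup} and (\ref{equ:schwarz}),
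$R$ satisfies (\ref{equ:small}) with $s$ in place of $\sigma$. We embed $\varphi_{Z'}$ in the
same way. Since $4B r_{Ms} \leq r_{2s}$, the estimate for $2s$ gives the hypothesis on $h$ in
lemma \ref{lem:ext}. Its conclusion is the estimate for $s$. The lower bounds on $s$ used in
this step do not involve $Z$, $Z'$ or $h$, so (\ref{equ:claim}) holds for
$\sigma \geq \sigma_{0}$.

Now we apply lemma \ref{lem:ext} to $R=Z$ and $R'=Z'$. The hypothesis on $h$ follows from
(\ref{equ:claim}), since $4B r_{M \sigma} = r_{s_{1}}$. Let us check (\ref{equ:small}). Let
$s = x \sigma$ with $1 \leq x \leq M$, so that $\log x \geq (x-1)/M$. For a monomial of $Z$,
the inequalities (\ref{equ:cone}) and (\ref{equ:delta}) give
\[ \frac{W_{s}(\alpha,\omega)}{W_{\sigma}(\alpha,\omega)} \leq
e^{\delta (x-1) K \deg {\mathbf m}} \leq x^{(\deg {\mathbf m})/d} =
\left( \frac{r_{\sigma,2}}{r_{s,2}} \right)^{\deg {\mathbf m}} . \]
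Hence $\| Z \|_{s,2} \leq \| Z \|_{\sigma,2} < \sigma^{-4}$. The same inequalities give
$e^{2 \delta M \sigma |\omega|} \leq 8^{\deg {\mathbf m}}$. Since
$8B r_{M \sigma} \leq r_{\sigma}/8$, we get
$|Z|_{8B r_{M \sigma}, 2 \delta M \sigma} \leq \| Z \|_{\sigma,0} < \sigma^{-4}$. The same
holds for $Z'$.

We obtain an admissible $U$ such that $\| U \|_{\sigma,0}' \leq 1/\sigma$,
$h = \Id + U(0,\cdot)$, and $\Id+U$ conjugates $X+Z$ to $X+Z'$. Then $(U,Z)$ and $(0,Z')$ are
both solutions in proposition \ref{pro:fix} for $R=0$, $R'=Z'$ and $j=0$. Therefore $U=0$
and $Z=Z'$.
\end{proof}

It remains to remove the restriction on the jet of the conjugation. For $s \in \C$ we write
$Z^{s}(t,z) = Z(t+s,z)$. If $\Phi_{t}$ is the flow of $X+Z$, then
\begin{equation}
\label{equ:shift}
\varphi_{Z^{s}} = \Phi_{s} \circ \varphi_{Z} \circ \Phi_{s}^{-1} , \qquad
\Phi_{s} \equiv \exp (sX) \ \text{ modulo } G_{q+d} .
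\end{equation}

\begin{pro}
\label{pro:full}
Suppose that $\lambda_{1}, \hdots, \lambda_{n}$ are linearly independent over
${\mathbb Q}$. Then $\varphi, \varphi' \in {\mathcal D}$ are conjugated in $G_{0}$ if and
only if there is $s \in \C$ such that $Z_{\sigma}(\varphi') = Z_{\sigma}(\varphi)^{s}$ for
all large $\sigma$. The equality for a single $\sigma$ is sufficient.
\end{pro}
\begin{proof}
Sufficiency follows from (\ref{equ:shift}). Let $h \in G_{0}$ conjugate $\varphi$ to
$\varphi'$. It conjugates the generators, so $\ord (h_{*} X - X) > q+d$. We claim that
$h \equiv \exp (sX)$ modulo $G_{q}$ for some $s$.

If $h \notin G_{q}$, the part $V$ of lowest degree of $h-\Id$ commutes with $X_{0}$. Write
$V = \sum_{\beta} z^{\beta} \sum_{l} v_{\beta,l} z_{l} \partial_{l}$, with
$\beta \in \Z^{n} \setminus \{0\}$ and $v_{\beta} \in \C^{n}$. The equation $[X_{0},V]=0$
means $(\lambda \cdot \beta) v_{\beta} = (\mu \cdot v_{\beta}) \lambda$ for all $\beta$. If
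$v_{\beta} \neq 0$ then $v_{\beta}$ is a multiple of $\lambda$ and
$\lambda \cdot (\beta - \mu) = 0$, so $\beta = \mu$. Thus $V = s X_{0}$. The same argument
applies to $\exp (-sX) \circ h \in G_{d}$, whose lowest part can not have degree $d$. Hence
this germ belongs to $G_{q}$, and the claim is proved.

Let $Z = Z_{\sigma}(\varphi)$. By (\ref{equ:cone}), its monomials satisfy
$|e^{i \omega s}| \leq e^{\kappa (\deg {\mathbf m})/d}$ for large $\sigma$. Then
$\| Z^{s} \|_{\sigma,2} \leq \| Z \|_{\sigma,3}$, and $Z^{s} \in {\mathcal B}_{\sigma}$ by
(\ref{equ:level3}). The claim and (\ref{equ:shift}) show that $\varphi_{Z^{s}}$ is conjugated
to $\varphi'$ in $G_{q}$. Theorem \ref{teo:main} gives $Z^{s} = Z_{\sigma}(\varphi')$.
\end{proof}

\begin{rem}
This completes the classification of the generic germs of $\cn{2}$. If
$\lambda_{1} \notin \R$ then proposition \ref{pro:full} applies, and $G_{0}$ contains all
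tangent to the identity germs by lemma \ref{lem:generic}. Whether a tangent to the identity
change of coordinates puts two germs in the same set ${\mathcal D}$ is a question about
finite jets. Finally, the linear part of a conjugation between germs with the same leading
term $P$ preserves $P$. For generic $P$ there are finitely many such linear maps, since they
permute the $k+2 \geq 3$ characteristic directions and the scalar ones are $k$-th roots of
unity.
\end{rem}

\section{Embeddability}
\label{sec:emb}
In this section $\sigma \geq \sigma_{0}$, $Z \in {\mathcal B}_{\sigma}$ and
$\varphi = \varphi_{Z}$. We write $\varphi^{s} = \exp (s \log \varphi)$.

\begin{cor}
\label{cor:emb}
Let $s \in \R$. Then $\varphi^{s}$ converges if and only if $Z^{s}=Z$. In particular
$\varphi$ is embeddable if and only if $Z$ does not depend on $t$.
\end{cor}
\begin{proof}
We have $Z^{s} \in {\mathcal B}_{\sigma}$. By (\ref{equ:shift}), the formal diffeomorphism
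$\hat{h} = \Phi_{s} \circ \varphi^{-s} \in \hat{G}_{q}$ conjugates $\varphi_{Z}$ to
$\varphi_{Z^{s}}$. If $\varphi^{s}$ converges, then $Z^{s}=Z$ by theorem \ref{teo:main}.

Conversely, if $Z^{s}=Z$ then $\hat{h}$ preserves $\log \varphi$. The lowest part $V$ of
$\hat{h} - \Id$ satisfies $DV \cdot X_{0} = DX_{0} \cdot V$. Measure a polynomial by the sum
of the moduli of its coefficients. The left-hand side is at least $q/C$ times the size of
$V$, and the right-hand side is at most $C$ times that size. We may assume $q_{0}>C^{2}$, and
then $V=0$. Thus $\varphi^{s} = \Phi_{s}$ converges.

If $\log \varphi$ converges then so does every $\varphi^{s}$, and $Z$ is autonomous. If $Z$
is autonomous then $\log \varphi = X+Z$.
\end{proof}

\begin{cor}
\label{cor:onesided}
Suppose that the non-zero frequencies of $Z$ all have the same sign, and let $\bar{Z}$ be the
mean of $Z$ in $t$. Then $\varphi$ is formally conjugated to $\exp (X + \bar{Z})$. Hence the
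formal class of any embeddable germ of Poincar\'e type contains an infinite-dimensional family
of non-embeddable germs, no two of which are conjugated in $G_{q}$.
\end{cor}
\begin{proof}
Assume that the sign is positive. By (\ref{equ:cone}), the Taylor coefficients of $Z$ are
polynomials in $e^{2 \pi i t}$. We look for a formal $U$, with positive frequencies only,
such that
\[ \partial_{t} U = (X+Z) \circ (\Id+U) - X - \bar{Z} - DU \cdot (X + \bar{Z}) . \]
The right-hand side then has positive frequencies only. Its part of degree $e$ involves only
the parts of $U$ of degree $<e$. So we can solve the equation degree by degree, and
$\Id + U(0,\cdot)$ is the formal conjugation. For the last assertion, take the normal form of
an embeddable germ, which is autonomous. Add to it any small non-zero normal series with
positive frequencies, and use corollary \ref{cor:emb} and theorem \ref{teo:main}.
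\end{proof}

\begin{cor}
In a holomorphic family $(\psi_{a})$ of elements of ${\mathcal D}$, the parameters $a$ for
which $\psi_{a}$ is embeddable form an analytic set.
\end{cor}
\begin{proof}
Locally in $a$, the same $\sigma$ works in the proof of theorem \ref{teo:main} (1). The
contractions in propositions \ref{pro:embed} and \ref{pro:fix} are uniform and holomorphic in
$a$. Hence the coefficients of $Z_{\sigma}(\psi_{a})$ are holomorphic functions of $a$. Our
set is the common zero set of those with $\omega \neq 0$.
\end{proof}

\section{Remarks and generalizations}
The normal form depends on $\sigma$, and we do not obtain one twist that works for all of
${\mathcal D}$. Theorem \ref{teo:main} says that each ball ${\mathcal B}_{\sigma}$ with
$\sigma \geq \sigma_{0}$ injects into the moduli space ${\mathcal D}/G_{q}$, and that each
class lies in its image for all large $\sigma$. The twist also depends on the object to be
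normalized in \cite{E:twist,T1,T2}.

In corollary \ref{cor:onesided}, put $u = e^{\pm 2 \pi i t}$. Then $\varphi$ is the holonomy
of the $u$-axis for the saddle-node $\pm 2 \pi i \, u \, \partial / \partial u + X + Z$, whose
center manifold $u=0$ converges. For $n=1$ this is the one-sided situation of Martinet and
Ramis \cite{MR}. We do not know which normal forms with frequencies of both signs are formally
conjugated to embeddable germs.

The germs of Poincar\'e type are not limited to those of lemma \ref{lem:generic}. The monomial
$z^{\mu}$ may involve several variables, and the fixed point need not be isolated. The linear
part may have Jordan blocks, as for $(x + \lambda xy, y + x + y^{2})$ with $p=(3,1)$ and
$\lambda \notin (-\infty,0]$.

The Poincar\'e condition is used to make $|\lambda \cdot \alpha|$ comparable to $|\alpha|$,
and the proof does not work without it. For $n \geq 3$, lemma \ref{lem:generic} covers a set
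of leading terms with non-empty interior, but we do not claim that this set is dense. For
$n=2$ it leaves out the divergence-free leading terms, for which $\lambda_{1} = -(k+1)$. It
also leaves out the family $\varphi_{\Delta,w}$ of \cite{Rib}, for which $\lambda_{1}=0$. In
particular we do not answer Rib\'on's question on the series that occur as transport mappings
of that family.

\end{document}
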